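# Weak pinning localizes every monotone gradient interface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deuschel and Velenik proved that a pinning potential of arbitrarily small strength $\varepsilon$ localizes a two-dimensional interface with smooth, uniformly convex interaction, with variance $O(|\log\varepsilon|)$. We remove both convexity and smoothness. The interaction need only be even, monotone and of superlogarithmic growth, and it may take the value $+\infty$. For this whole class we determine the exact order of the variance and, for $\delta$-pinning, of the contact density and the susceptibility. The key estimate is new even without pinning: it proves the Brascamp–Lieb–Lebowitz conjecture for monotone potentials, including uniformly random real Lipschitz functions.

## 1. Introduction

### The model

Let $d\ge2$. Write $|x|$ for the sup-norm on $\mathbb Z^d$, $B_R(x)=\{z:|z-x|\le R\}$ and $B_R=B_R(0)$. Let $S\not\ni0$ be a finite symmetric generating set of $\mathbb Z^d$, and put $\Delta=|S|$ and $\rho=\max_{k\in S}|k|$. Edges and paths refer to the graph in which $x\sim y$ iff $y-x\in S$.

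The interactions $\Psi_k=\Psi_{-k}:\mathbb R\to[0,\infty]$, $k\in S$, satisfy the following.

**(H)** $\Psi_k$ is even and nondecreasing on $[0,\infty)$, $\Psi_k(0)=\Psi_k(0+)=0$, and $\Psi_k(t)/\log t\to\infty$ as $t\to\infty$.

Up to an additive constant, (H) includes:

- every nonconstant even convex function that is finite near $0$, such as $|t|$, $t^4$ and the hammock potential $\infty\cdot1_{|t|>1}$;
- nonconvex and discontinuous functions such as $|t|^{1/2}$ and $\lfloor|t|\rfloor$.

For $a>0$ let $\chi_a$ be the uniform law on $[-a,a]$, and let $\chi_0=\delta_0$. For finite $\Lambda$ and $\varepsilon\ge0$, consider the probability measure
$$
\mu(d\phi)\propto \exp\Big(-\sum_{xy\cap\Lambda\ne\emptyset}\Psi_{y-x}(\phi_y-\phi_x)\Big)\prod_{x\in\Lambda}\big(d\phi_x+\varepsilon\chi_a(d\phi_x)\big),\qquad \phi=0\text{ off }\Lambda .
$$
The case $a=0$ is $\delta$-pinning. A square well of half-width $a$ and depth $b$ corresponds to $\varepsilon=2a(e^b-1)$. The positive constants $c,C,\varepsilon_0$ depend only on $S$ and $(\Psi_k)$, and on a subscript if one is shown.

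### Previous results

*With pinning, $d=2$.* Localization of the Gaussian field is due to Dunlop, Magnen, Rivasseau and Roche [DMRR] and to Bolthausen and Brydges [BB]. Deuschel and Velenik [DV, Theorem 2.1] treated convex $C^2$ interactions with $\Psi_k''\ge c>0$ along a generating set. They proved that the variance is bounded, and is at most $4a^2+C|\log\varepsilon|$ for small $\varepsilon$. Ioffe and Velenik [IV] proved exponential decay of correlations for $\delta$-pinning when $c\le\Psi''\le C$.

Bolthausen and Velenik [BV] proved a matching variance lower bound when $0\le\Psi''\le C$. They identified $\varepsilon|\log\varepsilon|^{-1/2}$ as the effective density of pinned sites, from below for uniformly convex $\Psi$ and from above for Gaussian $\Psi$. For Gaussian $\delta$-pinning they also found the leading constant of the variance and the order $\varepsilon^{1/2}|\log\varepsilon|^{-3/4}$ of the mass. I know of no theorem on localization by arbitrarily weak pinning in $d=2$ without uniform convexity.

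*Without pinning.* Brascamp, Lieb and Lebowitz [BLL] conjectured that the variance is of Gaussian order whenever $\int e^{-\beta\Psi}<\infty$ for all $\beta>0$. For monotone $\Psi$, this is exactly the growth condition in (H). The broadest upper bounds known to me are these.

- Magazinov and Peled [MaP] treat convex $\Psi$ with $\Psi''>0$ almost everywhere.
- Dario [Da] treats convex $C^2$ potentials with $\Psi''\asymp|t|^{p-2}$ at infinity, $p>2$, on the torus.
- Sellke [Se] treats potentials with $\Psi'(t)\ge\min(ct,(1+c)/t)$. See also Buchholz, Cotar and Schweiger [BCS] for $\Psi'(t)\ge ct$.

None of these covers all convex potentials, or the hammock. The lower bound for the hammock in $d=2$ is due to Miloš and Peled [MiP].

### New results

Assume (H) throughout.

**Theorem 1.** *Let $d=2$. For all $a\ge0$, $\varepsilon>0$, finite $\Lambda$ and $x\in\Lambda$,*
$$\mu(\phi_x^2)\le 3a^2+C\log(2+1/\varepsilon).$$
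*If $\varepsilon\le\varepsilon_0$ and $B_{\varepsilon^{-1/4}}(x)\subset\Lambda$, then also $\mu(\phi_x^2)\ge c|\log\varepsilon|-a^2$.*

**Theorem 2.** *Let $d=2$, $a=0$ and $0<\varepsilon\le\varepsilon_0$.*

*(a) If $B_{\varepsilon^{-1/4}}(x)\subset\Lambda$, then*
$$c\,\varepsilon|\log\varepsilon|^{-1/2}\le\mu(\phi_x=0)\le C\varepsilon|\log\varepsilon|^{-1/2}.$$

*(b) For all finite $\Lambda$ and $f:\Lambda\to\mathbb R$,*
$$\operatorname{Var}_\mu\langle f,\phi\rangle\le C\varepsilon^{-1}|\log\varepsilon|^{3/2}\|f\|_2^2 .$$
*The reverse inequality, with $c$ in place of $C$, holds for $f=1_{B_n}$ if $n\ge1/\varepsilon$ and $B_{3n}\subset\Lambda$.*

**Theorem 3.** *Let $\varepsilon=0$. If $d\ge3$, then $\mu(\phi_x^2)\le C$ for all $\Lambda$ and $x$. If $d=2$ and $\Lambda=B_L$ with $L\ge2$, then $c\log L\le\mu(\phi_0^2)\le C\log L$.*

Every interaction allowed in [DV] satisfies (H) once constants are discarded. Theorem 2(b) also gives the optimal dependence on $\varepsilon$ in [DV, Theorem 2.3]. We do not claim exponential decay of correlations in this generality.

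### Method

We write $\mu$ as a mixture of uniform measures on polytopes. On a polytope, the variance is represented by a vector field $F=(F_z)$ tangent to the boundary. This is a hard-wall version of the Helffer–Sjöstrand formula [HS].

Tangency forces $F_x=F_y$ on the facet where the constraint on the edge $xy$ is tight. We show that enough facets can usually be reached by changing boundedly many heights. This bounds the lattice gradient of $F$ and replaces the Brascamp–Lieb inequality. Degenerate Helffer–Sjöstrand conductances were previously handled, by a different method, in [Da].

## 2. Random polytopes

We write $\partial$ for the gradient in the variables $\phi$. We use three standard facts.

- **Sections.** Under the uniform law on a centrally symmetric convex body $\Omega$, a nonzero linear form $l$ has an even log-concave density $p$ (Brunn). Hence
$$t\mapsto t^{-1}\operatorname{vol}(\Omega\cap\{|l|\le t\})\quad\text{is nonincreasing}.\tag{1}$$
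Moreover $p(0)^2\operatorname{Var}(l)\le1/2$ [He].
- **Poincaré inequality** [PW]. Under the uniform law on a convex body of diameter $h$, $\operatorname{Var}g\le h^2\,\mathbb E|\partial g|^2$.
- **Holley's criterion** [KR]. If two densities satisfy $p(\phi\wedge\phi')p'(\phi\vee\phi')\ge p(\phi)p'(\phi')$, then $p'$ stochastically dominates $p$.

We combine the usual expansion over pinned sets [BB, DV] with a layer-cake decomposition (compare [BCS]). By (H), for every edge $e$ there is a probability measure $\pi_e$ on $(0,\infty)$, with all moments finite, such that $e^{-\Psi_e(t)}=\pi_e([|t|,\infty))$ for $t=0$ and for almost every $t$. Thus $\mu$ is the $\phi$-marginal of the law of $(A,r,\phi)$, $A\subset\Lambda$, proportional to
$$
\varepsilon^{|A|}\prod_e 1_{|\nabla_e\phi|\le r_e}\,\pi_e(dr_e)\prod_{x\in A}\chi_a(d\phi_x)\prod_{x\in\Lambda\setminus A}d\phi_x .\tag{2}
$$
For finite $D$, put
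$$\Omega(D,r)=\{\phi:\ \phi=0\text{ off }D,\ \ |\nabla_e\phi|\le r_e\text{ for all }e\}\subset\mathbb R^D.$$
Given $(A,r)$, the field is uniform on
$$\Omega_a(A,r)=\Omega(\Lambda,r)\cap\{|\phi_x|\le a\text{ for }x\in A\}.$$
For $a=0$ this is $\Omega(\Lambda\setminus A,r)$, with volume taken in $\mathbb R^{\Lambda\setminus A}$.

Given $A$ and all other lengths, $r_e$ has law proportional to $v(t)\pi_e(dt)$, where $v(t)$ is the volume of the polytope when $r_e=t$. The function $v$ is nondecreasing, and $v(t)/t$ is nonincreasing by (1). So this law lies stochastically between $\pi_e$ and its size-biased version. Consequently, conditionally on $A$,
$$
\mathbb P(r_e\le t\mid r_{e'},\,e'\ne e)\le\omega(t),\qquad \mathbb E(r_e^p\mid r_{e'},\,e'\neq e)\le C_p\quad(p\ge1),\tag{3}
$$
where $\omega(t)=\max_e\pi_e((0,t])\to0$ as $t\to0$.

Call any law of $r$ that satisfies (3) *admissible*. In the *$D$-model*, $r$ has an admissible law and, given $r$, the field $\phi$ is uniform on $\Omega(D,r)$. We write $\mathbb E_r$ for expectation given $r$. All estimates for this model are uniform in $D$ and in the admissible law.

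The first lemma is the square-well comparison of [DV].

**Lemma 4.** *The $L^2$ norms of $\phi_x$ under the uniform laws on $\Omega_a(A,r)$ and $\Omega(\Lambda\setminus A,r)$ differ by at most $a$.*

*Proof.* Condition on $\phi|_A$. All values outside $\Lambda\setminus A$ then lie in $[-a,a]$. The Lipschitz constraints are preserved by $\wedge$ and $\vee$, so Holley's criterion compares this boundary condition with the constant ones $\pm a$. Thus the first law of $\phi_x$ lies stochastically between the translates of the second by $\pm a$. Now use the quantile coupling. ∎

Put $m_x=\min_{e\ni x}r_e$.

**Lemma 5.** *Let $X\subset\Lambda\setminus A$ consist of pairwise nonadjacent sites. Let $\Omega'$ be the projection of $\Omega=\Omega_a(A,r)$ that forgets the coordinates in $X$. Then*
$$\operatorname{vol}\Omega\ge\operatorname{vol}\Omega'\prod_{x\in X}\big(2^{-\Delta^2}m_x\big).$$

*Proof.* Each fibre of the projection is a product of intervals. The interval at $x$ has length
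$$\min_{z,z'\sim x}(r_{xz}+r_{xz'}+\phi_z-\phi_{z'}).$$
On the symmetric convex body $\Omega'$ we have $|\phi_z-\phi_{z'}|\le r_{xz}+r_{xz'}$. Halve these at most $\Delta^2|X|$ bounds one after another. By (1), each step retains at least half of the volume. On the remaining set, the interval at $x$ has length at least $m_x$. ∎

The *slack* of an edge is $s_e=r_e-|\nabla_e\phi|$. The slack of a path is the sum of the slacks of its edges. For deterministic equal lengths, an estimate of the following kind was proved by Cohen-Alloro and Peled [CP] using cluster reflections.

**Lemma 6.** *For every $\delta>0$ there is $\eta>0$ such that, in the $D$-model, every finite edge set $H$ satisfies*
$$\mathbb P(s_e\le\eta\text{ for all }e\in H)\le\delta^{|H|}.$$

*Proof.* Choose an endpoint $x_e$ of each $e\in H$, in $D$ if possible. Retain $n\ge|H|/(\Delta(\Delta+1))$ edges whose chosen endpoints are distinct and nonadjacent.

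Fix a small $t>\eta$. By (3), the probability that $m_{x_e}\le t$ for at least $n/2$ retained edges is at most $2^n(\Delta\omega(t))^{n/2}$.

Otherwise fix $r$, and let $X$ be the set of retained endpoints with $m_x>t$, so $|X|\ge n/2$. If some $x_e\in X$ is outside $D$, then $s_e=r_e>\eta$ and the event is impossible. If $X\subset D$, the event has volume at most $(2\eta)^{|X|}\operatorname{vol}\Omega'$. By Lemma 5, with $\Lambda=D$ and $A=\emptyset$, its probability is at most $(2^{\Delta^2+1}\eta/t)^{|X|}$. Choose first $t$, and then $\eta$, small. ∎

## 3. The variance upper bound

For each $x$, enumerate $\mathbb Z^d\setminus D$ as $y_1(x),y_2(x),\dots$ in order of distance from $x$. Put $T_j(x)=|x-y_j(x)|$ and
$$
\theta_{x,j}(z)=\Big((1+|z-x|)^{1-d}+(1+|z-y_j(x)|)^{1-d}\Big)1_{|z-x|\le T_j(x)} .
$$
Then $\|\theta_{x,j}\|_2^2\le C$ if $d\ge3$, and $\|\theta_{x,j}\|_2^2\le C\log(2+T_j(x))$ if $d=2$.

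**Proposition 7.** *In the $D$-model, for every $f:D\to\mathbb R$,*
$$
\big(\mathbb E\langle f,\phi\rangle^2\big)^{1/2}\le C\sum_{j\ge1}j^{-10}\Big\|\sum_x|f_x|\,\theta_{x,j}\Big\|_2 .\tag{4}
$$
*In particular, $\mathbb E\phi_x^2\le C$ if $d\geq3$. If $d=2$, then*
$$\mathbb E\phi_x^2\le CL_x,\qquad L_x:=\sum_{j\ge1} j^{-10}\log(2+T_j(x)).\tag{5}$$

The last two assertions follow from (4) by Cauchy–Schwarz. We prove (4) in six steps. Put $g=\langle f,\phi\rangle$ and $V=\mathbb Eg^2$, which is finite by (3).

### Step 1. A tangent vector field

Fix $r$ and write $\Omega=\Omega(D,r)$. By symmetry, $g$ has mean zero on $\Omega$. Let $u$ be the mean-zero solution of the Neumann problem
$$\int_\Omega\partial u\cdot\partial\psi=\int_\Omega g\psi\qquad\text{for all }\psi\in H^1(\Omega).$$
Convexity of $\Omega$ gives
$$u\in H^2(\Omega),\qquad \int_\Omega\sum_{z,z'}(\partial_z\partial_{z'}u)^2\le\int_\Omega g^2.\tag{6}$$

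We recall why the constant is $1$; see [Gr, §§3.1–3.2]. On a smooth convex domain, the right side of (6) minus the left side is the boundary integral of the second fundamental form evaluated at $\partial u$. This is nonnegative. Take smooth convex domains $\Omega_n\downarrow\Omega$ and solve the problem on each, with $g$ minus its mean. By this estimate and the Poincaré inequality, the solutions are bounded in $H^2(\Omega_n)$. A weak limit of their restrictions to $\Omega$ solves the problem on $\Omega$ and satisfies (6).

Define $F_z=|\partial_zu|$ for $z\in D$, and $F_z=0$ for $z\notin D$. Taking $\psi=g$, using (6), and averaging over $r$, we obtain
$$
V\le\sum_x|f_x|\,\mathbb EF_x,\qquad \sum_z\mathbb E|\partial F_z|^2\le V.\tag{7}
$$
Jointly measurable versions in $(r,\phi)$ exist because $u$ is the $H^1$ limit of its polynomial Galerkin approximations.

Since $u\in H^2$, its normal derivative vanishes in the trace sense. This gives:

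**(T)** On every facet given by a constraint $\phi_z-\phi_{z'}=r_{zz'}$, we have $F_z=F_{z'}$.

For a box $B$, let $\mathbb E^B$ denote expectation given $r$ and $\phi|_{B^c}$. This is the uniform average over a convex *section* of $\Omega$ in the coordinates $U=B\cap D$.

On almost every section, $F$ is in $H^1$ and satisfies (T). Indeed, approximate $F$ by smooth functions in $H^1(\Omega)$, hence also in $L^2$ of the boundary, and apply Fubini. Put
$$Q_B=\sum_{z:\ \operatorname{dist}(z,B)\le\rho}|\partial F_z|^2 .$$

### Step 2. An approximate maximum principle

Let $\underline F_z$ be the maximum of $\min_{w\in\gamma}F_w$ over self-avoiding paths $\gamma$ that start at $z$ and end on first reaching $U^c$. Put $G^B=F-\underline F$. Then $G^B\ge0$, and $G^B=0$ off $U$.

Every section has diameter at most
$$h_B=2|B|^{1/2}\sum_{e\cap B\ne\emptyset}r_e .$$
We claim that
$$\mathbb E^B(G^B_x)^2\le8|B|^2h_B^2\,\mathbb E^BQ_B.\tag{8}$$

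Each $\underline F_z$, $z\in U$, is obtained by finitely many maxima and minima from the $F_w$ appearing in $Q_B$. Hence $|\partial G_z^B|\le2Q_B^{1/2}$.

Suppose that $z\in U$, $z'\sim z$ and $F_z=F_{z'}$. Prefixing the edge $zz'$ to a path and erasing loops shows that $\underline F_z\ge\underline F_{z'}$. The reverse inequality follows by symmetry if $z'\in U$, and from $\underline F_{z'}=F_{z'}=F_z$ otherwise. Thus $G^B$ satisfies (T). As it vanishes off $U$, the field $(G_z^B)_{z\in U}$ is tangent to the boundary of the section.

For $x\in U$, the divergence theorem therefore gives
$$
\mathbb E^BG_x^B=-\mathbb E^B\Big[(\phi_x-\mathbb E^B\phi_x)\sum_{z\in U}\partial_zG_z^B\Big]\le2|B|h_B\,(\mathbb E^BQ_B)^{1/2}.
$$
By the Poincaré inequality, the conditional variance of $G_x^B$ is at most $4h_B^2\mathbb E^BQ_B$. This proves (8).

### Step 3. Increments at good sites

An integer $K\ge\rho$ and constants $M$ and $\kappa\in(0,1)$ will be fixed in Step 4. Call a site $x$ *good* if, with $B=B_K(x)$:

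- **(G1)** every edge meeting $B$ has $r_e\le M$ and $s_e\ge6\kappa$;
- **(G2)** every path from $x$ to $B^c$ has slack at least $7M$.

We claim that for $y\sim x$,
$$\mathbb E\big[(F_x-F_y)^2;\ x\text{ good}\big]\le C(K,M,\kappa)\,\mathbb EQ_B.\tag{9}$$
It suffices to prove $\mathbb E^B(F_x-F_y)^2\le C\,\mathbb E^BQ_B$ on almost every section that contains a configuration $\phi$ for which $x$ is good. Fix such a section and such a $\phi$. We may assume that $x$ or $y$ is in $D$.

Form a graph $\mathcal G$ from the edges meeting $U=B\cap D$. Identify all sites outside $D$ with one vertex $o$, of height $0$, and keep only one shortest edge from each family of parallel edges. The remaining vertices outside $U$ form a set $W\subset D\setminus B$. The graph $\mathcal G$ is simple, and its constraints define the section.

**Choosing a path.** Take a simple path in $\mathcal G$ from $x$ to $y$ that minimizes $\sum(r_e-3\kappa)$. Since $r_e\ge6\kappa$, its total $r$-length is at most $2M$.

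Each of its vertices other than $o$ is joined to $x$ or to $y$ by a subpath avoiding $o$. Such a vertex is therefore joined to $x$ by a lattice path of $r$-length at most $3M$. By (G2), it lies in $U$, and every lattice path from it to $W$ has slack at least $4M$.

Let $e=vw$ be an edge of the chosen path, labelled so that $v\in U$. Any path $\gamma$ from $v$ to $w$ in $\mathcal G-e$ has at least two edges. By minimality,
$$\sum_{e'\in\gamma}(r_{e'}-\kappa)\ge r_e-3\kappa+4\kappa>r_e.\tag{10}$$

**Making $e$ tight.** Put $\sigma=r_e-(\phi_v-\phi_w)\in[0,2M]$. Give each oriented edge of $\mathcal G-e$ the cost
$$\mathsf c(z,z')=r_{zz'}-\kappa-(\phi_z-\phi_{z'})\ge s_{zz'}/2.$$
Now identify $W\cup\{o\}$ with one vertex $*$. Let $\mathsf d(z)\in[0,\infty]$ be the least cost of a path from $z$ to $w$ in the resulting graph.

We have $\mathsf d(v)\ge\sigma$. To see this, consider a simple path from $v$ to $w$.

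- If it uses no edge meeting $W$, it is a path in $\mathcal G-e$. The heights telescope, and its cost exceeds $\sigma$ by (10).
- Otherwise, since it visits $*$ at most once, it contains a lattice path joining $W$ to a vertex of $\{v,w\}\setminus\{o\}$. Its cost is then at least $2M\ge\sigma$.

Define
$$\psi_z=\phi_z+\min(\sigma,\mathsf d(z))-\min(\sigma,\mathsf d(*)).$$
Then $\psi=\phi$ on $W\cup\{o\}$, and $\psi_v-\psi_w=r_e$. Since $\mathsf d(z)\le\mathsf c(z,z')+\mathsf d(z')$, every other edge of $\mathcal G$ has slack at least $\kappa$ in $\psi$.

**Using tangency.** It follows that the section contains the prism $\Pi$ of configurations $\phi'$ with
$$
|\phi'_z-\psi_z|\le\kappa/4\quad(z\in U\setminus\{v\}),\qquad \phi'_v=\phi'_w+r_e-t,\quad 0\le t\le\kappa/4 .
$$
Its volume is at least $(\kappa/4)^{|B|}$, and its base $t=0$ lies in the facet of $e$. By (T), $F_v-F_w$ vanishes on the base. Integration in $t$ gives
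$$\int_\Pi(F_v-F_w)^2\le\int_\Pi|\partial(F_v-F_w)|^2 .$$
By (G1), the diameter and volume of the section are bounded in terms of $K$ and $M$. The Poincaré inequality on the section now yields
$$\mathbb E^B(F_v-F_w)^2\le C(K,M,\kappa)\,\mathbb E^BQ_B.$$
Summing over the at most $|B|$ edges of the chosen path proves (9).

### Step 4. Bad blocks are rare

Partition $\mathbb Z^d$ into cubic blocks of side $K$. Call a block *good* if all sites within distance $K$ of it are good, and *bad* otherwise. Take $K$ so large that any two nearest neighbours in $\mathbb Z^d$ are joined by a path staying within distance $K$ of them.

For any $\beta>0$, the parameters can be chosen so that
$$\mathbb P(j\text{ given blocks are all bad})\le\beta^j\qquad\text{for all }j.\tag{11}$$
Put $M=\sqrt K$ and $n=\lfloor K/\rho\rfloor$. The $3K$-neighbourhood of a bad block contains at least one of the following:

1. an edge with $r_e>M$;
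2. a self-avoiding path of $n$ edges with slack less than $7M$;
3. an edge with $s_e<6\kappa$.

Consider $i$ blocks whose $3K$-neighbourhoods are disjoint. The constants in the next three bounds do not depend on $K$.

By (3) with $p=2d+2$, all of them are of type 1 with probability at most $(C/K)^i$.

Take $\eta$ from Lemma 6 for $\delta=(4\Delta)^{-2}$. For large $K$, a path of type 2 has at least $n/2$ edges of slack at most $\eta$. So all the blocks are of type 2 with probability at most
$$(CK^d\Delta^n2^n\delta^{n/2})^i=(CK^d2^{-n})^i.$$

Given $K$, Lemma 6 lets us choose $\kappa$ so that all are of type 3 with probability at most $K^{-i}$.

Any $j$ blocks contain $j'\ge j/C_d$ blocks with disjoint $3K$-neighbourhoods. If these are all bad, at least $j'/3$ of them have a common type. A union bound over the type and the subset proves (11) for large $K$.

### Step 5. Going around bad regions

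Blocks are *adjacent* if they share a face, and *$*$-adjacent* if they touch. A *bad cluster* is a $*$-connected component of bad blocks. The *hull* of a finite cluster is its union with the finite connected components of its complement. Its *contour* is the set of blocks outside the hull that are $*$-adjacent to the hull.

We use the following standard facts, valid for $d\ge2$.

- Hulls of distinct clusters are nested or disjoint.
- Contour blocks are $*$-adjacent to the cluster itself, hence good. The contour is connected through faces [Ke, Lemma 2.23].
- The hull of a $*$-connected set of $n$ blocks lies in a cube of side $n$ blocks. At most $C_d^n$ such sets contain a given block in their hull.

Fix the parameters so that (11) holds with $2C_d\beta\le1/2$. Almost surely all bad clusters are finite, and each block lies in finitely many hulls.

For a block $\mathfrak b$, let $\Gamma(\mathfrak b)$ be the contour of the maximal hull containing it. If there is no such hull, put $\Gamma(\mathfrak b)=\{\mathfrak b\}$ and call the sites of $\mathfrak b$ *exposed*.

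If $\mathfrak b$ and $\mathfrak b'$ are adjacent, then $\Gamma(\mathfrak b)\cup\Gamma(\mathfrak b')$ is a connected set of good blocks. This is clear if both are in no hull, or both are in the same maximal hull. Otherwise, say $\mathfrak b$ is in a maximal hull that does not contain $\mathfrak b'$. Then $\mathfrak b$ belongs to the cluster itself, and $\mathfrak b'\in\Gamma(\mathfrak b)$ is good. If $\mathfrak b'$ were in another maximal hull, the same reasoning would make it bad. Hence $\Gamma(\mathfrak b')=\{\mathfrak b'\}\subset\Gamma(\mathfrak b)$.

For a site $x$ in the block $\mathfrak b$, put $\hat x=x$ if $x$ is exposed. Otherwise let $\hat x$ be the lexicographically first site of $\Gamma(\mathfrak b)$. Write $\hat F_x=F_{\hat x}$.

Let $R_x$ be the least $R$ such that $B_R(x)$ contains the $K$-neighbourhood of $\Gamma(\mathfrak b')$ for every $\mathfrak b'$ equal or adjacent to $\mathfrak b$. By (11) and the counting fact above,
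$$\mathbb P(R_x\ge R)\le Ce^{-cR}.$$
Define
$$
Z_{x,R}=G_x^{B_R(x)}+\sum_{z\in B_R(x)}1_{z\text{ good}}\sum_{z'\sim z}|F_z-F_{z'}| .
$$
For every nearest neighbour $x'$ of $x$ in $\mathbb Z^d$,
$$|\hat F_x-\hat F_{x'}|\le Z_{x,R_x},\qquad F_x\le\hat F_x+Z_{x,R_x}.\tag{12}$$

The first inequality holds because $\hat x$ and $\hat x'$ are joined by a self-avoiding path of good sites in $B_{R_x}(x)$.

The second is trivial if $x$ is exposed. Otherwise write $F_x=G_x^B+\underline F_x$ with $B=B_{R_x}(x)$, and take a path attaining $\underline F_x$. If it ends outside $D$, then $\underline F_x=0$. If not, it leaves $B$, and hence leaves the maximal hull containing $x$. Since $\rho\le K$, it visits a site $z$ of $\Gamma(\mathfrak b)$. Then $\underline F_x\le F_z$, and $z$ is joined to $\hat x$ by a path of good sites in $B$. This proves (12).

Put $\alpha_x=\|Z_{x,R_x}\|_{L^{3/2}}$. By (3), $\|h_B\|_{L^{12}}\le C|B|^{3/2}$, and by (8), $\|G^B_x/h_B\|_{L^2}\le C|B|(\mathbb EQ_B)^{1/2}$. Together with (9) and Hölder's inequality, with $\frac23=\frac12+\frac1{12}+\frac1{12}$, this gives
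$$
\alpha_x\le C\sum_{R\ge1}R^{3d}\,\mathbb P(R_x=R)^{1/12}\Big(\sum_{z\in B_{R+2K}(x)}\mathbb E|\partial F_z|^2\Big)^{1/2}.
$$
Square, apply Cauchy–Schwarz in $R$, and sum over $x$. By (7),
$$\sum_x\alpha_x^2\le CV.\tag{13}$$

### Step 6. Connecting to an exposed zero

Fix $x$, and let $J$ be the first index $j$ for which $y_j=y_j(x)$ is exposed. Then $\hat F_{y_J}=0$.

Suppose that $J>j$. Take the maximal hull containing $y_1$, then the maximal hull containing the first of $y_1,\dots,y_j$ not yet covered, and so on. This produces disjoint bad clusters whose total size $n$ satisfies $(Kn)^d\ge j$. There are at most $2^n$ ordered lists of sizes with sum $n$. For each list there are at most $C_d^n$ choices of clusters, because each hull must contain a block determined by the previous ones. By (11),
$$\mathbb P(J>j)\le\sum_{n\ge j^{1/d}/K}2^{-n}.$$
In particular, $J<\infty$ almost surely and $\mathbb P(J=j)^{1/3}\le Cj^{-10}$.

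Next we bound $\hat F_x-\hat F_{y_j}$. Choose a point $\xi$ uniformly in the real cube $x+[-T_j(x),T_j(x)]^d$, and follow the segments from $x$ to $\xi$ and from $\xi$ to $y_j$. The unit cubes centred at lattice sites that are crossed form a nearest-neighbour path. By a solid-angle bound, this path visits $z$ with probability at most $C\theta_{x,j}(z)$. Apply (12) and the triangle inequality along the path, and average over $\xi$:
$$\|\hat F_x-\hat F_{y_j}\|_{L^{3/2}}\le C\langle\theta_{x,j},\alpha\rangle .$$
Using (12), Hölder's inequality and $\theta_{x,1}(x)\ge1$, we conclude that
$$
\mathbb EF_x\le\alpha_x+\sum_j\mathbb E\big[|\hat F_x-\hat F_{y_j}|;\,J=j\big]\le C\sum_jj^{-10}\langle\theta_{x,j},\alpha\rangle .
$$
Insert this in (7) and use (13):
$$V\le CV^{1/2}\sum_jj^{-10}\Big\|\sum_x|f_x|\,\theta_{x,j}\Big\|_2 .$$
This proves Proposition 7. ∎

## 4. The variance lower bound

Let $\mathcal D(\tau)$ be the sum of $(\tau_z-\tau_{z'})^2$ over nearest-neighbour pairs of $\mathbb Z^d$. The next argument is of Mermin–Wagner type. The idea of moving nearly tight clusters rigidly comes from Richthammer [Ri] and Miloš and Peled [MiP].

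**Proposition 8.** *Let $f\ge0$, and let $\tau\ge0$ be nonzero and vanish off $D$. In the $D$-model,*
$$\mathbb E\Big[\big(\mathbb E_r\langle f,\phi\rangle^2\big)^{1/2}\Big]\ge c\,\langle f,\tau\rangle\,\mathcal D(\tau)^{-1/2}.$$

*Proof.* Choose $\eta$ so that Lemma 6 holds with threshold $2\eta$ and $\delta=1/(2\Delta)$. Let $\mathcal C_t(z)$ be the cluster of $z$ formed by the edges with $s_e\le t$. Counting paths shows that $\mathcal C_{2\eta}(z)=\{z\}$ with probability at least $1/2$, and that its radius has an exponential tail. Define
$$\Phi_z=\frac1\eta\int_0^\eta\min_{\mathcal C_t(z)}\tau\;dt .$$
Then $0\le\Phi\le\tau$ and $\mathbb E\Phi_z\ge\tau_z/2$.

Changing $\phi$ by $h$ in sup-norm changes each slack by at most $2h$. Since the integrand is monotone in $t$, the function $\Phi_z$ is Lipschitz in $\phi$, and
$$|\partial\Phi_z|\le\frac2\eta\Big(\tau_z-\min_{\mathcal C_{2\eta}(z)}\tau\Big).$$
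The squared oscillation of $\tau$ on $B_R(z)$ is at most $CR$ times its Dirichlet energy in that box. Hence $\mathcal E_r:=\sum_z\mathbb E_r|\partial\Phi_z|^2$ satisfies $\mathbb E\mathcal E_r\le C\mathcal D(\tau)$.

For $z\sim z'$, the two clusters coincide when $t\ge s_{zz'}$. Therefore $|\Phi_z-\Phi_{z'}|\le s_{zz'}\|\tau\|_\infty/\eta$. So $\Phi$ is tangent to the boundary, and for small $|t|$ the map $\phi\mapsto\phi+t\Phi(\phi)$ sends $\Omega(D,r)$ injectively into itself. It follows that $\mathbb E_r\det(I+t\,\partial\Phi)\le1$ for both signs of $t$. The second-order term gives
$$\mathbb E_r(\operatorname{div}\Phi)^2\le\mathbb E_r\operatorname{tr}\big((\partial\Phi)^2\big)\le\mathcal E_r .$$
By the divergence theorem,
$$\mathbb E_r\langle f,\Phi\rangle=-\mathbb E_r\big[\langle f,\phi\rangle\operatorname{div}\Phi\big]\le\big(\mathbb E_r\langle f,\phi\rangle^2\big)^{1/2}\mathcal E_r^{1/2}.$$
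The left side is at most $\langle f,\tau\rangle$ and has mean at least $\langle f,\tau\rangle/2$. It is therefore at least $\langle f,\tau\rangle/4$ with probability at least $1/3$. Also $\mathcal E_r\le6C\mathcal D(\tau)$ with probability at least $5/6$. Both events hold with probability at least $1/6$, which proves the claim. ∎

Take $f=1_{\{x\}}$ and $\tau_z=\log_+\frac{1+N}{1+|z-x|}$, for which $\mathcal D(\tau)\le C\log N$ when $d=2$. We obtain
$$\mathbb E\big[(\mathbb E_r\phi_x^2)^{1/2}\big]\ge c\sqrt{\log N}\qquad\text{if }d=2,\ N\ge2,\ B_N(x)\subset D.\tag{14}$$

**Proof of Theorem 3.** For $\varepsilon=0$, (2) is a $D$-model with $D=\Lambda$. Apply Proposition 7 and (14), noting that $T_j(0)\le L+j$ when $\Lambda=B_L$. ∎

## 5. The pinned set

From now on $d=2$, and $\mathbb P$ is the law (2). Let $\nu$ be the law of $A$. The quantities $T_j(x)$, $L_x$ and $\theta_{x,j}$ refer to the random set $D=\Lambda\setminus A$. As in [DV, IV, BV], we study the effect of inserting pinned sites.

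### Inserting one site

For $x\in\Lambda\setminus A$, put
$$\lambda(A,x)=\frac{\nu(A\cup\{x\})}{\nu(A)}=\frac{\varepsilon}{2a}\,\mathbb P(|\phi_x|\le a\mid A).$$
For $a=0$, the right side means $\varepsilon$ times the conditional density of $\phi_x$ at $0$, defined by volumes of sections.

The conditional density is even and nonincreasing on $[0,\infty)$, since it is a mixture of such densities. Compare its average on $[-a,a]$ with its average on $[-t,t]$, where $t=a+2\mathbb E(|\phi_x|\mid A)$. Markov's inequality gives
$$\lambda(A,x)\ge\frac{\varepsilon}{4a+8\,\mathbb E(|\phi_x|\mid A)}.\tag{15}$$

For an upper bound, let $p_r$ be the density of $\phi_x$ under the uniform law on $\Omega_a(A,r)$. Let $\mathbb E'$ average $r$ under its law given the pinned set $A\cup\{x\}$, which is admissible. Then
$$\frac1{\lambda(A,x)}=\frac1\varepsilon\,\mathbb E'\frac1{\int p_r\,d\chi_a}\ge\frac1\varepsilon\,\mathbb E'\frac1{p_r(0)}.$$
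A section has volume at most that of the projection, so Lemma 5 gives $1/p_r(0)\ge2^{-\Delta^2}m_x$. By (3), $\mathbb E'm_x\ge c$. Hence $\lambda\le C\varepsilon$, and
$$\mathbb P(x\in A)\le C\varepsilon,\qquad \mathbb P(x,y\in A)\le C\varepsilon^2\quad(x\ne y).\tag{16}$$
If $a=0$, we may instead use $1/p_r(0)\ge(2\mathbb E_r\phi_x^2)^{1/2}$ and (14). This gives
$$\lambda(A,x)\le C\varepsilon/\sqrt{\log N}\qquad\text{if }N\ge2,\ B_N(x)\subset\Lambda\setminus A.\tag{17}$$

### Distances to pinned sites

Fix $x\in\mathbb Z^2$ and write $T=T_1(x)$. Suppose that $\lambda_*(A)\in(0,1]$ is a lower bound for $\lambda(A',z)$ whenever
$$A\subset A'\subset A\cup B_{T-1}(x),\qquad z\in B_{T-1}(x)\setminus A'.$$
Then, for every integer $k\ge1$,
$$\mathbb E\big[(T^2\lambda_*)^k\big]\le2k^k.\tag{18}$$

To prove this, add to $A$ any $k$-element set $X\subset B_{T-1}(x)$. This multiplies its weight by at least $\lambda_*^k$. The map $(A,X)\mapsto A\cup X$ is injective, because $X$ consists of the $k$ points of $A\cup X$ nearest to $x$. If $T^2\ge k$, there are at least $(T^2/k)^k$ choices of $X$. Summing the weights gives $\mathbb E[(T^2\lambda_*/k)^k;\,T^2\ge k]\le1$. The event $T^2<k$ contributes at most $k^k$ to (18).

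Bounds on $T_1$ extend to $T_j$. For $\ell\ge1$,
$$
\sup_x\|T_1(x)\|_{L^k}\le C_k\ell\ \text{ for all }k\quad\Longrightarrow\quad\sup_x\|T_j(x)\|_{L^k}\le C'_kj^2\ell\ \text{ for all }j,k.\tag{19}
$$
Indeed, $B_{3jR}(x)$ contains $j$ disjoint balls of integer radius $R$. So $\mathbb P(T_j(x)>3jR)\le j(C_k\ell/R)^k$ for every $k$, and integrating this tail gives (19).

### Proof of Theorem 1

Every $z\in B_{T-1}(x)$ is joined to $A\cup\Lambda^c$ by a path of at most $CT$ edges. By (3), $\mathbb E(|\phi_z|\mid A')\le a+CT$ for $A'\supset A$. By (15), when $T\ge1$ we may take
$$\lambda_*=\frac{c}{\ell_0T},\qquad \ell_0=2+\frac{1+a}{\varepsilon}.$$
Then (18) and (19) give $\|T_j(x)\|_{L^k}\le C_kj^2\ell_0$. Hence
$$\|L_x\|_{L^k}\le C_k\log\ell_0.\tag{20}$$

Given $A$, the law of $r$ is admissible. Lemma 4 and (5) therefore yield
$$\mu(\phi_x^2)\le2a^2+C\,\mathbb EL_x\le2a^2+C\log(1+a)+C\log(2+1/\varepsilon).$$
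Since $C\log(1+a)\le a^2+C^2$, the upper bound follows.

For the lower bound, let $N=\lfloor\varepsilon^{-1/4}\rfloor$. By (16), for small $\varepsilon$ the set $A$ misses $B_N(x)$ with probability at least $1/2$. For each such $A$, Lemma 4 and (14) give $\mathbb E(\phi_x^2\mid A)\ge c\log N-a^2$. ∎

### Proof of Theorem 2

Now $a=0$, so $A=\{x\in\Lambda:\phi_x=0\}$ almost surely. Put
$$q=\varepsilon|\log\varepsilon|^{-1/2},\qquad \ell=q^{-1/2},\qquad N=\lfloor\varepsilon^{-1/4}\rfloor.$$

**Contact density.** We have $\mathbb P(x\in A)=\mathbb E[\lambda(A,x);\,x\notin A]$. By (15) and (5), $\lambda(A,x)\ge c\varepsilon L_x^{-1/2}$. By (16) and (20), with probability at least $1/2$ we have both $x\notin A$ and $L_x\le C|\log\varepsilon|$. Hence $\mathbb P(x\in A)\ge cq$.

For the upper bound, distinguish whether $B_N(x)$ contains another pinned site. By (16) and (17),
$$\mathbb P(x\in A)\le C\varepsilon^2N^2+C\varepsilon/\sqrt{\log N}\le Cq.$$
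This proves (a).

**Upper bound in (b).** If $z\in B_{T-1}(x)$ and $A'\supset A$, then $T_j(z)$ computed for $A'$ is at most $2T_j(x)$ computed for $A$. By (5) and (15), we may now take $\lambda_*=c\varepsilon L_x^{-1/2}$ in (18).

Cauchy–Schwarz and (20) give $\|T_1(x)\|_{L^k}\le C_k\ell$. By (19), $\|T_j(x)\|_{L^k}\le C_kj^2\ell$.

Put $Y=T_j(x)+T_j(x')$. Then
$$\langle\theta_{x,j},\theta_{x',j}\rangle\le C\log(2+Y)\,1_{|x-x'|\le Y}.$$
Cauchy–Schwarz and the sixth moment of $Y$ give
$$\mathbb E\langle\theta_{x,j},\theta_{x',j}\rangle\le C\log(2+j^2\ell)\Big(1+\frac{|x-x'|}{j^2\ell}\Big)^{-3}.$$
The sum of the right side over $x'$ is at most $Cj^4\ell^2\log(2+j^2\ell)$.

Apply (4) given $A$, square, and average over $A$. Using $2|f_xf_{x'}|\le f_x^2+f_{x'}^2$, we obtain
$$
\mu\big(\langle f,\phi\rangle^2\big)\le C\|f\|_2^2\sum_jj^{-6}\ell^2\log(2+j^2\ell)\le C\varepsilon^{-1}|\log\varepsilon|^{3/2}\|f\|_2^2 .
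$$

**Lower bound in (b).** Let $f=1_{B_n}$ and $m=|A\cap B_{2n}|$. By (a), $m\le Cn^2q$ with probability at least $1/2$. For such $A$, define
$$
\tau_z=\min\Big\{1,\ \big(2-|z|/n\big)_+,\ \min_{y\in A\cap B_{2n}}\frac{\log(1+|z-y|)}{\log(1+N)}\Big\}.
$$
This function vanishes off $\Lambda\setminus A$. For small $\varepsilon$,
$$\langle f,\tau\rangle\ge|B_n|-m|B_N|\ge|B_n|/2 .$$
The Dirichlet energy of a minimum is at most the sum of the energies. Truncating each term at $1$, we get
$$\mathcal D(\tau)\le C+\frac{Cm}{\log N}\le\frac{Cn^2q}{|\log\varepsilon|},$$
where the last step uses $n\ge1/\varepsilon$. Proposition 8 now gives
$$
\mathbb E\big(\langle f,\phi\rangle^2\mid A\big)\ge c\,n^2|\log\varepsilon|/q\ge c\,\varepsilon^{-1}|\log\varepsilon|^{3/2}\|f\|_2^2 .
$$
Average over $A$. Since $\mu(\langle f,\phi\rangle)=0$ by symmetry, this proves (b). ∎

## References

- [BB] E. Bolthausen, D. Brydges, *Localization and decay of correlations for a pinned lattice free field in dimension two*, IMS Lecture Notes Monogr. Ser. 36 (2001).
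- [BCS] S. Buchholz, C. Cotar, F. Schweiger, *Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field*, arXiv:2608.14526.
- [BLL] H. J. Brascamp, E. H. Lieb, J. L. Lebowitz, *The statistical mechanics of anharmonic lattices*, Bull. Inst. Internat. Statist. 46 (1975).
- [BV] E. Bolthausen, Y. Velenik, *Critical behavior of the massless free field at the depinning transition*, Comm. Math. Phys. 223 (2001).
- [CP] O. Cohen-Alloro, R. Peled, *Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms*, Ann. Appl. Probab. 30 (2020).
- [Da] P. Dario, *Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models*, arXiv:2302.00547.
- [DMRR] F. Dunlop, J. Magnen, V. Rivasseau, P. Roche, *Pinning of an interface by a weak potential*, J. Stat. Phys. 66 (1992).
- [DV] J.-D. Deuschel, Y. Velenik, *Non-Gaussian surface pinned by a weak potential*, Probab. Theory Related Fields 116 (2000).
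- [Gr] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
- [He] D. Hensley, *Slicing convex bodies: bounds for slice area in terms of the body's covariance*, Proc. Amer. Math. Soc. 79 (1980).
- [HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).
- [IV] D. Ioffe, Y. Velenik, *A note on the decay of correlations under $\delta$-pinning*, Probab. Theory Related Fields 116 (2000).
- [Ke] H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. 1180 (1986).
- [KR] S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities I*, J. Multivariate Anal. 10 (1980).
- [MaP] A. Magazinov, R. Peled, *Concentration inequalities for log-concave distributions with applications to random surface fluctuations*, Ann. Probab. 50 (2022).
- [MiP] P. Miloš, R. Peled, *Delocalization of two-dimensional random surfaces with hard-core constraints*, Comm. Math. Phys. 340 (2015).
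- [PW] L. E. Payne, H. F. Weinberger, *An optimal Poincaré inequality for convex domains*, Arch. Rational Mech. Anal. 5 (1960); M. Bebendorf, *A note on the Poincaré inequality for convex domains*, Z. Anal. Anwend. 22 (2003).
- [Ri] T. Richthammer, *Translation-invariance of two-dimensional Gibbsian point processes*, Comm. Math. Phys. 274 (2007).
- [Se] M. Sellke, *Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality*, arXiv:2402.18737.
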